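\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}{\mathbf{p}}
\DeclareMathOperator{\st}{st}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title{Sharp Zarankiewicz exponents for semi-algebraic hypergraphs with planar parts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider $K_{u,\dots,u}$-free semi-algebraic $k$-partite hypergraphs with $k-1$ parts in the plane and one part in $\R^d$. We determine their maximum number of hyperedges, up to an arbitrarily small loss in the exponent, for all $k,d\ge2$, all $u\ge d$ and all sizes of the parts. When every part has $n$ vertices the answer is
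$$n^{k-\frac{j+1}{2j+1}+o(1)},\qquad j=\min(k-1,d-1).$$
The bounds of Do and of Tidor and Yu have $j=(k-1)(d-1)$ instead. For example, when $k=3$ the exponent is $7/3$ for $d=2$, and $12/5$ for every $d\ge3$.
\end{abstract}

\section{Introduction}

How many edges can a bipartite graph have if it contains no $K_{u,u}$? For parts of size $n$, the K\H{o}v\'ari--S\'os--Tur\'an theorem \cite{KST} gives $O(n^{2-1/u})$, an exponent that tends to $2$ as $u$ grows. Graphs defined by a few polynomial inequalities behave differently. Fox, Pach, Sheffer, Suk and Zahl \cite{Fox} bounded their number of edges with exponents that depend only on the dimensions in which the vertices lie.

Their bound is not optimal when one part is planar and the other lies in $\R^d$ with $d\ge3$. Sharir and Zahl \cite{SZ} proved that $m$ points and $n$ algebraic curves from a $d$-dimensional family have
\begin{equation}\label{eq:SZ}
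O\big((mn)^\eps\big(m^{\frac{2d}{5d-4}}n^{\frac{5d-6}{5d-4}}+m^{2/3}n^{2/3}+m+n\big)\big)
\end{equation}
incidences. The biclique partitions of Agarwal, Ezra and Sharir \cite{AES} extend \eqref{eq:SZ} to $K_{u,u}$-free semi-algebraic graphs. For $n$ points and $n$ circles, the resulting exponent $15/11$ was recently lowered to $61/45$ in \cite{Cut}.

\subsection*{Semi-algebraic hypergraphs}
Let $P_i\subset\R^{d_i}$ be a set of $n_i$ points for $1\le i\le k$. A hypergraph $\E\subset P_1\times\dots\times P_k$ is \emph{semi-algebraic with description complexity $t$} if membership in $\E$ is a Boolean combination of $t$ conditions $f_j\ge0$, where the $f_j$ are polynomials of degree at most $t$. It is \emph{$K_{u,\dots,u}$-free} if it contains no product of $k$ sets of size $u$.

\begin{thm}[Do \cite{Do}]\label{thm:Do}
If $\E$ is semi-algebraic with description complexity $t$ and $K_{u,\dots,u}$-free, then
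$$|\E|=O_{t,k,u,\vec d,\eps}\Big((n_1\cdots n_k)^{1+\eps}\sum_{\emptyset\ne I\subset[k]}\ \prod_{i\in I}n_i^{-a_{i,I}}\Big),\qquad a_{i,I}=\frac{1/(d_i-1)}{|I|-1+\sum_{l\in I}1/(d_l-1)}.$$
\end{thm}

Tidor and Yu \cite{TY} removed the $\eps$, keeping the same exponents. Do asked whether the bound is tight. We find the correct exponents whenever all parts but one are planar.

\subsection*{Notation}
Write $a_+=\max(a,0)$. For a vector $\vec s=(s_1,\dots,s_{k-1})$ of non-negative integers, put
$$T_{\vec s}=\Big(n_k\prod_{i<k}n_i^{s_i(s_i+1)/2}\Big)^{-1/\sigma(\vec s)},\qquad \sigma(\vec s)=1+\sum_{i<k}\frac{s_i(s_i+3)}2 .$$
Let $\Psi_d(\vec n)$ be the largest of the numbers
$$n_i^{-1}\quad(i<k),\qquad (n_in_j)^{-1/3}\quad(i<j<k),\qquad T_{\vec s}\quad(s_1+\dots+s_{k-1}\le d-1).$$

\subsection*{Our results}

\begin{thm}[Main Theorem]\label{thm:main}
Let $k,d\ge2$, let $P_1,\dots,P_{k-1}\subset\R^2$ and let $P_k\subset\R^d$. If $\E$ is semi-algebraic with description complexity $t$ and $K_{u,\dots,u}$-free, then for every $\eps>0$,
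$$|\E|=O_{t,k,u,d,\eps}\big((n_1\cdots n_k)^{1+\eps}\,\Psi_d(\vec n)\big).$$
\end{thm}

\begin{thm}\label{thm:lower}
For all $k,d\ge2$ and all $n_1,\dots,n_k$, there is such a hypergraph that has description complexity $O_d(1)$, is $K_{d,\dots,d}$-free, and has $\Omega_{k,d}(n_1\cdots n_k\,\Psi_d(\vec n))$ hyperedges.
\end{thm}

\begin{remark}
(i) When all $n_i=n$, the largest term is $T_{\vec s}$ with $j=\min(k-1,d-1)$ entries equal to $1$ and the others $0$. The optimal exponent is therefore $k-\frac{j+1}{2j+1}$. Theorem \ref{thm:Do} gives the same expression with $j=(k-1)(d-1)$, so the improvement is a power of $n$ unless $k=d=2$.

(ii) When $k=3$, $d\geq3$ and the parts have equal size, we get $n^{12/5+\eps}$. The exponent in Theorem \ref{thm:Do} is $22/9$ for $d=3$ and tends to $5/2$ as $d$ grows.

(iii) When $k=2$, with $m$ points in the plane and $n$ in $\R^d$, the bound is
$$O\Big((mn)^\eps\Big(n+\sum_{s=1}^d m^{\frac2{s+1}}n^{1-\frac2{s(s+1)}}\Big)\Big).$$
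\end{remark}

\subsection*{Applications}
The main theorem improves Do's bound for triangles of almost unit area. Its case $k=2$ improves \eqref{eq:SZ}.

\subsection*{Organization}
Section \ref{sec:prelim} collects the tools. Section \ref{sec:plane} proves a statement about consecutive neighbours in a planar graph, and Section \ref{sec:main} deduces the main theorem from it. Sections \ref{sec:app} and \ref{sec:disc} contain applications and open problems. One lemma and Theorem \ref{thm:lower} are proved in the appendices.

\section{Preliminary}\label{sec:prelim}

\subsection{Pseudofinite dimension}
We argue by contradiction, using Hrushovski's coarse dimension \cite{Hr} on an ultraproduct of counterexamples. A self-contained account is in \cite[Section 2.1]{BB}.

Each factor of the ultraproduct is the real field, expanded by $\mathbb Z$, a well-ordering, the data of the hypergraph, and a number $\xi$ that tends to infinity along the sequence. Finite sets can be coded in this structure. Hence cardinalities and explicit constructions are definable, and the well-ordering makes choices definable. Statements with uniform constants pass to the ultraproduct, in which we now work.

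\emph{Bounded} means bounded by a standard number. We write $a\lesssim b$ or $a=O(b)$ if $|a/b|$ is bounded, $a\asymp b$ if also $b\lesssim a$, and $a\ll b$ or $a=o(b)$ if $a/b$ is infinitesimal. The standard part is denoted by $\st$.

For a definable set $X$, put $\delta(X)=\st(\log|X|/\log\xi)$. For a tuple $a$ and a countable set $A$, let $\delta(a/A)$ be the infimum of $\delta(X)$ over the $A$-definable sets $X\ni a$. We apply this only to tuples with $\delta(a)<\infty$. The following facts are standard.
\begin{itemize}
\item $\delta(ab/A)=\delta(a/A)+\delta(b/Aa)$.
\item $\delta(a/A)$ depends only on the type of $a$ together with $A$.
\item A countable decreasing intersection of $A$-definable sets $X_i$ contains some $a$ with $\delta(a/A)=\inf\delta(X_i)$.
\end{itemize}
Thus $\delta$ behaves like entropy. Put $I(a;b/A)=\delta(a/A)-\delta(a/Ab)$; this is non-negative and symmetric in $a,b$. We call $a$ and $b$ \emph{independent over $A$} if it vanishes. We say that $b$ \emph{determines} $a$ if $\delta(a/b)=0$, as happens when $b$ leaves boundedly many possibilities for $a$.

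We write $a'\equiv_Aa$, and call $a'$ a \emph{conjugate} of $a$ over $A$, if both satisfy the same formulas over $A$. In that case every $b$ has a counterpart $b'$ with $a'b'\equiv_Aab$.

Integers of size $O(\log\xi)$ have dimension $0$. Naming countably many of them as constants changes no dimension, and we do this silently whenever we choose one.

\begin{lem}\label{lem:order}
Let $A\subset B$ be countable and let $f$ be an $A$-definable real function. Every $a$ has a conjugate $a'$ over $A$ such that $\delta(a'/B)=\delta(a/A)$ and $f(a')\le f(a)$.
\end{lem}
\begin{proof}
Let $X\ni a$ be $A$-definable and pseudofinite, and let $\theta$ be rational. At most $\xi^\theta$ elements $b\in X$ satisfy $|\{c\in X:f(c)\le f(b)\}|\le\xi^\theta$, and they form an $A$-definable set. Hence $\{c\in X:f(c)\le f(a)\}$ has dimension at least $\delta(a/A)$. Apply the third fact above, over $Ba$.
\end{proof}

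\subsection{Polynomial partitioning}
We use the theorem of Guth and Katz \cite{GK} together with the component bound of \cite[Theorem A.2]{ST}.

\begin{thm}\label{thm:part}
For a finite set $Q\subset\R^d$ and $D\ge1$, there is a nonzero polynomial $g$ of degree at most $D$ such that every connected component (cell) of $\R^d\setminus Z(g)$ contains $O_d(|Q|/D^d)$ points of $Q$. There are $O_d(D^d)$ cells, and the zero set of a nonzero polynomial of bounded degree meets $O(D^{d-1})$ of them.
\end{thm}

Say that $Q$ is in \emph{general position} if the coordinates of its points are algebraically independent. Then $Z(g)$ contains fewer than $\binom{D+d}d$ points of $Q$.

\subsection{Algebraic functions}
Let $F(x,y)$ be a nonzero real polynomial of bounded degree. Its \emph{singular values} are the complex zeros of the leading coefficient and the discriminant of its squarefree part, taken with respect to $y$. Over an interval between consecutive real singular values, the real roots of $F$ form disjoint graphs. A \emph{band} of $F$ is the open region between two consecutive graphs.

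The two \emph{boundary functions} of a band continue holomorphically away from the singular values, and their difference has no zero there. If $F$ divides $F'$, then a band of $F'$ that meets a band of $F$ is contained in it. We write $\|g\|_J=\sup_J|g|$.

\begin{lem}\label{lem:alg}
There is a standard integer $L$, depending only on the degree bound, such that the following hold for every difference $g\not\equiv0$ of two boundary functions, possibly of different bands.
\begin{enumerate}
\item[(i)] If $g$ is holomorphic on $|z-x|<r$, then it has at most $L$ zeros $\zeta_i$ there, counted with multiplicity. For $|z-x|\le r/2$ we have $g(z)=\kappa h(z)\prod(z-\zeta_i)$, where $\kappa$ is constant, $|h|\asymp1$ and $h(z)=1+O(|z-x|/r)$.
\item[(ii)] Let $x\in J'\subset J$ be intervals, put $\rho=|J'|/|J|$, and let $g$ be holomorphic on $|z-x|<10|J|$. Then $|g|\lesssim\|g\|_J$ on $|z-x|\le5|J|$, and
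$$\|g\|_{J'}\gtrsim\rho^L\|g\|_J,\qquad \|g-g(x)\|_{J'}\lesssim\rho\|g\|_J .$$
If $s\in J$ and $|g(s)|\ll\|g\|_{J'}$, then $g$ has a zero $\zeta$ with $|\zeta-s|\ll|s-x|+|J'|$.
\item[(iii)] Let both functions be defined on an interval $V\subset(a,\infty)$. Call $r$ \emph{near} $V$ if $r\asymp s-a$ for some $s\in V$. Suppose that no singular value $\zeta$ has $|\zeta-a|$ near $V$, and expand $g=\sum c^\alpha(z-a)^\alpha$ in a Puiseux--Laurent series on the corresponding annulus.

If no branch of $g$ has a zero at a radius near $V$, then $g(s)=(1+o(1))c(s-a)^\alpha$ on $V$ for some $c,\alpha$. Otherwise $|c^\alpha|r^\alpha\asymp|c^\beta|r^\beta\ne0$ for some $r$ near $V$ and some $\alpha\ne\beta$ in a finite set that depends only on the degree bound.
\end{enumerate}
\end{lem}
\begin{proof}
A non-constant algebraic function $h$ of bounded degree takes each value boundedly often. Suppose it is holomorphic and zero-free on a disc of radius $r$. Then the image of $\log h$ contains no disc of large radius, so Bloch's theorem gives $|h'/h|\lesssim1/r$ at the centre. Applying this to $g/\prod(z-\zeta_i)$ proves (i).

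By (i), $\|g\|_{J'}\asymp|\kappa|\prod(|J'|+|x-\zeta_i|)$, and similarly for $J$. Together with Cauchy's estimate, this gives the inequalities in (ii). If the last assertion of (ii) failed, then $|s-\zeta_i|\gtrsim|J'|+|x-\zeta_i|$ for every $i$, and so $|g(s)|\gtrsim\|g\|_{J'}$.

For (iii), put $\hat g(w)=g(a+e^w)$. This function is holomorphic, with bounded imaginary period, on a vertical strip that extends infinitely far beyond $\log(V-a)$ on both sides. It has boundedly many zeros per period, and $|\hat g'/\hat g|\lesssim1$ at distance at least $1$ from the zeros and the edges.

If there is no zero at a radius near $V$, then a strip with infinite margins is zero-free. The non-constant Fourier modes of $\hat g'/\hat g$ decay exponentially away from its edges, and integration gives the first conclusion.

In general, let $M(v)=\max_{\Re w=v}|\hat g|$. The convex function $\log M$ has bounded slope outside boundedly many intervals of bounded length. By convexity its slope is at most a uniform constant $C$ in absolute value throughout the inner part of the strip. Cauchy's estimates then show that the terms with $|\alpha|>C+1$ contribute $o(M)$ at radii near $V$. So the largest term is comparable to $M$, and at a zero a second term must be comparable to it.
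\end{proof}

\section{Consecutive neighbours in the plane}\label{sec:plane}

In this section $P$ and $Q$ are definable sets of finite dimension, $P$ consists of points of the plane with distinct abscissae, and $(S_f)_{f\in Q}$ is a definable family of bands of bounded degree. We fix $q\in Q$ and $p=(x,y)\in P\cap S_q$ with
$$N:=\delta(p/q)=\delta(P\cap S_q)>0,$$
and we put $G=I(p;q)$. The points of $P\cap S_q$ are called \emph{neighbours}.

Cut the ordered list of abscissae of $P$ into runs of length $2^m$. A \emph{block} is the closed interval spanned by a run. For the block $U\ni x$, put $n(U)=\delta(p/qU)$. This is a $1$-Lipschitz function of $\st(m/\log_2\xi)$, so it takes every value from $0$ to $N$. Call $U$ \emph{proper} if $0<n(U)<N$.

The set of neighbours over $U$ has dimension exactly $n(U)$, because at most $|P\cap S_q|\xi^{-\theta}$ blocks carry $\xi^\theta$ neighbours each. A block is determined by any number it contains. Consequently a $p$-definable interval $V\ni x$ contains every block $U\ni x$ with $n(U)<\delta(p/qV)$.

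\begin{thm}\label{thm:plane}
For all $u$ and $\eps>0$, there is a proper block $U$ such that any neighbours $z_1,\dots,z_u$ over $U$ satisfy
$$\delta(z_1\dots z_u/p)\le\Sigma+\eps,\qquad\text{where }\ \Sigma=\sum_{l\ge1}(G-lN)_+ .$$
\end{thm}

Informally, a curve has $\xi^N$ points and the graph has density $\xi^{-G}$. After $l$ nearby points of the curve have been seen, only $\xi^{G-lN}$ candidates remain for the next one. For a grid this follows from Taylor expansion, in the spirit of Bombieri and Pila \cite{BP}. The work lies in showing that an arbitrary configuration has enough grid-like metric structure. Our multiscale analysis is modelled on the local entropy averages of Hochman and Shmerkin \cite{HS}, and Lemma \ref{lem:Z2} adapts the enumeration argument of Lutz and Stull \cite{LS}.

\subsection{Good tuples}
Let $\gamma$ and $\gamma^-$ be the upper and lower boundaries of $S_q$, and let $\omega=\gamma-\gamma^-$. After a reflection we may assume that
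$$\eta_0:=\gamma(x)-y\le\omega(x)/2 .$$

A tuple $w$ containing $p$ is \emph{$\eps$-good} if there is a proper block $U$ with the following property: for every proper block $U'\subset U$, all neighbours $z$ over $U\setminus U'$ have $\delta(z/w)\le\eps$.

It suffices to find, for every $\eps$, an $\eps$-good $w$ with $\delta(w/p)\le\Sigma+\eps$. To see this, take a proper $U'\subset U$ with $n(U')<n(U)$. Take a conjugate $w^*$ of $w$ over $qU$, independent of $p$ over $qU$. Its copy of $p$ is not over $U'$. So every neighbour over $U'$, including $p$, has dimension at most $\eps$ over $w^*$. Hence
$$\delta(pz_1\dots z_u)\le\delta(p)+\Sigma+(u+2)\eps$$
for all neighbours $z_i$ over $U'$.

From now on we fix $\eps$ and \emph{assume that $p$ itself is not $\eps$-good}. We will use the following observation. Let $z$ be a neighbour over a proper block $U$, and let $w$ contain $p$. Since a conjugate of $q$ over $w$ has a set of neighbours of dimension $n(U)$ over $U$,
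\begin{equation}\label{eq:test}
\delta(z/w)>n(U),\quad q'\equiv_wq,\quad I(z;q'/w)=0\quad\Longrightarrow\quad z\notin S_{q'} .
\end{equation}

The next lemma, proved in Appendix \ref{app:comb}, says that the neighbours do not accumulate geometrically at a point.

\begin{lem}\label{lem:comb}
If $a\ne x$ is $p$-definable, then $qa$ determines $\lfloor\log|x-a|\rfloor$.
\end{lem}

\subsection{Windows}
For $1\le2^m<|P|$, let $r_m(s)$ be the least $r$ such that $[s-r,s+r]$ contains at least $2^m+1$ abscissae of $P$. This is a $1$-Lipschitz function of $s$. Let $J(m)$ be the dyadic interval that contains $x$ and has length in $(r_m(x)/8,r_m(x)/4]$.

We claim that $\delta(J(m)/q)$ takes every value from $0$ to $N$. Mark every $2^m$-th abscissa, and let $a$ be the marked abscissa nearest to $x$. Then $|x-a|\le r_m(x)\asymp|x-a|+r_m(a)$, so $qa$ determines $J(m)$ by Lemma \ref{lem:comb}. For $m'>m$, the interval $J(m')$ leaves $O(2^{m'-m})$ choices for $a$. So $\delta(J(m)/q)$ is Lipschitz in $\st(m/\log_2\xi)$. It equals $N$ for $m=0$, and $0$ for the largest $m$, when there are at most two marks.

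For each rational $\lambda\in(0,N)$, fix such an interval $J_\lambda$ with $\delta(J_\lambda/q)=\lambda$. We call these intervals \emph{windows}. They are $p$-definable and nested, and \emph{later} windows have larger $\lambda$. Since $r_m$ is Lipschitz,
\begin{equation}\label{eq:local}
\text{every $s$ with $|s-x|\le2|J_\lambda|$ determines $J_\lambda$.}
\end{equation}
In particular, a window determines the earlier ones. Also $|J_\mu|\ll|J_\lambda|$ for $\mu>\lambda$, since otherwise $J_\lambda$ would determine $J_\mu$. By \eqref{eq:local} applied to an earlier window, no singular value for $q$ lies within $O(|J_\lambda|)$ of $x$.

For a window $J$, let $Q_J$ be the set of $f\in Q$ whose boundary functions are defined on $J$ and have no singular value within $20|J|$ of its midpoint. Thus $q\in Q_J$. We identify $f$ with its upper boundary function. An \emph{$\eta$-approximant on $J$} is an $f\in Q_J$ with $\|\gamma-f\|_J\lesssim\eta$. The \emph{offset} of a point $z=(s,t)$ is $|t-\gamma(s)|$.

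Let $z$ lie over $J$, and let $B\ni p$ be countable. By Lemma \ref{lem:order}, $z$ has a conjugate $z'=(s',t')$ over $qJ$ that is independent of $B$ over $qJ$ and whose offset is no larger. We call this \emph{resampling $z$ in $J$}. By independence and \eqref{eq:local},
\begin{equation}\label{eq:far}
|s'-x|>2|J'|\quad\text{for every later window }J'.
\end{equation}

\begin{lem}\label{lem:good}
If $f$ is an $\eta_0$-approximant on a window $J$, then $w=pf$ is $\eps$-good.
\end{lem}
\begin{proof}
Let $J'$ be a later window and put $h=f-f(x)+y$. By Lemma \ref{lem:alg}, on $J'$ we have $\gamma-h=(1+o(1))\eta_0$ and $\omega=(1+o(1))\omega(x)$. So the graph of the $w$-definable function $h$ lies in $S_q$ over $J'$.

Suppose that $w$ is not $\eps$-good. Then there are proper blocks $U_0\supset\dots\supset U_{2L+1}$ inside $J'$ with $n(U_0)<\eps$, and neighbours $z_l$ over $U_{l-1}\setminus U_l$ with $\delta(z_l/w)>\eps$. Take a conjugate $(q',z'_1,z'_2,\dots)$ of $(q,z_1,z_2,\dots)$ over $w$, independent of it over $w$. By \eqref{eq:test}, $z_l\notin S_{q'}$ and $z'_l\notin S_q$.

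Both bands contain the graph of $h$. The points $z_l$ and $z_l'$ lie on the same side of this graph, and over the same component of $U_{l-1}\setminus U_l$. So the difference of the two boundaries on that side changes sign on that component. Hence one of the two differences has more than $L$ zeros and is not identically zero, a contradiction.
\end{proof}

\subsection{The cost of approximating a curve}
For a window $J$ and $\eta>0$, define
\begin{align*}
R(J,\eta/A)&=\inf\{\delta(f/AJ): f\text{ is an $\eta$-approximant on }J\},\\
\Lambda(J,\eta)&=\inf\{I(z;q): z\text{ lies over $J$ and has offset}\lesssim\eta\}.
\end{align*}
Here $z$ is any point of finite dimension, not necessarily in $P$. Both functions take values in $[0,\delta(q)]$ and are non-decreasing as $\eta$ shrinks. The function $\Lambda$ is also non-decreasing as $J$ shrinks. By Lemma \ref{lem:good}, our goal is to find a window with $R(J,\eta_0/p)<\Sigma+\eps$.

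Let $X\subset Q_J$ be $AJ$-definable, let $f\in X$, and let $0<\theta<\delta(X)$ be rational. Let $r$ be the distance in $\|\cdot\|_J$ from $f$ to its $\lceil\xi^\theta\rceil$-th nearest element of $X$. We record two counting facts.
\begin{enumerate}
\item[(C1)] Some $f^*\in X$ within distance $r$ of $f$ has $\delta(f^*/AJ)\le\delta(X)-\theta$.
\item[(C2)] If $f'\in Q_J$ and $\delta(f/AJf')>\theta$, then $r\le2\|f-f'\|_J$.
\end{enumerate}
For (C1), a random subset of size $O(|X|\xi^{-\theta}\log|X|)$ meets the $\lceil\xi^\theta\rceil$ nearest elements of every member of $X$, and we choose such a subset definably. For (C2), $f$ is not among the $\lceil\xi^\theta\rceil$ elements of $X$ nearest to $f'$. Together these facts give
\begin{equation}\label{eq:net}
R(J,\eta/A)\le I(f;f'/AJ)\quad\text{for any two $\eta$-approximants $f,f'$ on $J$.}
\end{equation}

\begin{lem}\label{lem:pot}
If $f$ is an $\eta$-approximant on $J$, and $z$ lies over $J$ with offset $\lesssim\eta$, then
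$$\delta(z/Jf)-\delta(z/Jq)\le I(z;q)-\Lambda(J,\eta).$$
\end{lem}
\begin{proof}
Let $J=J_\lambda$. By Lemma \ref{lem:order}, choose $z'\equiv_{Jf}z$, independent of $q$ over $Jf$, whose vertical distance from $f$ is at most that of $z$. Its offset is $\lesssim\eta$. Since $z'$ determines $J$,
$$\Lambda(J,\eta)\le I(z';q)=\delta(z')-\lambda-\delta(z'/Jq)\le\delta(z)-\lambda-\delta(z/Jf).$$
Compare this with $I(z;q)=\delta(z)-\lambda-\delta(z/Jq)$.
\end{proof}

\begin{lem}\label{lem:Z1}
Let $J'$ be a later window than $J$, let $\eta'\le\eta$, and let $f$ be an $\eta$-approximant on $J$. Then
$$R(J',\eta'/f)\le(L+1)\big(\Lambda(J',\eta')-\Lambda(J,\eta)\big).$$
\end{lem}
\begin{proof}
Choose distinct windows $J=W_0\supset\dots\supset W_{L+1}=J'$. Let $z$ be any point over $J'$ with offset $\lesssim\eta'$. For $0\le l\le L$, obtain $z_l=(s_l,t_l)$ by resampling $z$ in $W_l$, independently of $p$, $f$ and $z_0,\dots,z_{l-1}$.

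Let $f'\in Q_J$ minimize $\max_l|t_l-f'(s_l)|$. Then $|(\gamma-f')(s_l)|\lesssim\eta'$ for all $l$. If $\|\gamma-f'\|_{J'}\gg\eta'$, then Lemma \ref{lem:alg}(ii) gives a zero of $\gamma-f'$ within $o(|s_l-x|)$ of each $s_l$. These $L+1$ zeros are distinct by \eqref{eq:far}, which is impossible. So $f'$ is an $\eta'$-approximant on $J'$.

Since $f'$ is definable from $J$ and the $z_l$, inequality \eqref{eq:net} and Lemma \ref{lem:pot} give
$$R(J',\eta'/f)\le I(z_0\dots z_L;q/fJ')\le\sum_l\big(\delta(z_l/W_lf)-\delta(z_l/W_lq)\big)\le(L+1)\big(I(z;q)-\Lambda(J,\eta)\big).$$
Take the infimum over $z$.
\end{proof}

\subsection{The windows are evenly spaced}
In this subsection and the next, fix a window $J_{\lambda^*}$ and \emph{assume that $k_0:=R(J_{\lambda^*},\eta_0/p)>0$}. We use only windows $J_\lambda$ with $\lambda\le\lambda^*$. Put
$$K(J,\eta)=\min\big(R(J,\eta/p),k_0\big).$$
This is $0$ for large $\eta$, and equals $k_0$ for $\eta\lesssim\eta_0$. For windows $J'\subset J$ with $\rho=|J'|/|J|$, we claim that
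\begin{equation}\label{eq:merge}
K(J',\rho\eta)\le K(J,\eta)\le K(J',\rho^L\eta).
\end{equation}

For the second inequality, replace an approximant on $J'$ by the element of $Q_J$ nearest to it on $J'$, and use Lemma \ref{lem:alg}(ii). For the first, let $f$ be an $\eta$-approximant on $J$. By the same lemma, the element of $Q_{J'}$ nearest to $f-f(x)+y$ is a $(\rho\eta+\eta_0)$-approximant on $J'$. So $K(J',\rho\eta+\eta_0)\le K(J,\eta)$. If the right side is less than $k_0$, this forces $\rho\eta\gg\eta_0$; otherwise there is nothing to prove.

\begin{lem}\label{lem:Z2}
Let $\lambda<\mu$, $J=J_\lambda$ and $\rho=|J_\mu|/|J|$. As $m$ ranges over the nonstandard integers, $K(J,\rho^{Lm})$ takes at most $3+2\delta(q)/(\mu-\lambda)$ values. For consecutive values $\kappa^-<\kappa^+$, there is an $m$ with $K(J,\rho^{Lm})\le\kappa^-$ and $K(J,\rho^{L(m+2)})\ge\kappa^+$.
\end{lem}
\begin{proof}
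Write $K(\eta)=K(J,\eta)$ and $R(\eta)=R(J,\eta/\emptyset)$. We first show that
\begin{equation}\label{eq:enum}
K(\eta_1)<K(\eta_2),\quad \eta_3=\rho^L\eta_2\gtrsim\eta_0\quad\Longrightarrow\quad R(\eta_3)-R(\eta_1)\ge\mu-\lambda .
\end{equation}

Let $\tau>0$ be standard. Take an $\eta_1$-approximant $f_1$ with $\delta(f_1/p)<K(\eta_2)$. Some $J$-definable set of dimension less than $R(\eta_1)+\tau$ contains an $\eta_1$-approximant. Replacing $f_1$ by the nearest element of that set, we may also assume that $\delta(f_1/J)<R(\eta_1)+\tau$. Then $\delta(f_1/qJ)<\tau$ by \eqref{eq:net}.

Again by \eqref{eq:net}, some $Jf_1$-definable set $X\subset Q_J$ with $\delta(X)<R(\eta_3)-R(\eta_1)+\tau$ contains an $\eta_3$-approximant. Let $f\in X$ minimize $|f(x)-y|$, so that $|(\gamma-f)(x)|\lesssim\eta_3$. Since $\delta(f/p)\le\delta(f_1/p)<K(\eta_2)$, we have $\|\gamma-f\|_J\gg\eta_2$, and hence $\|\gamma-f\|_{J_\mu}\gg\eta_3$. By Lemma \ref{lem:alg}(ii), $\gamma-f$ has a zero within $o(|J_\mu|)$ of $x$. So $qfJ$ determines $J_\mu$, and
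$$\mu-\lambda\le\delta(f/qJ)\le R(\eta_3)-R(\eta_1)+2\tau.$$
This proves \eqref{eq:enum}.

Now suppose that $m_0<m_1<\cdots$ give strictly increasing values of $K$, all less than $k_0$. By \eqref{eq:enum}, $R$ increases by at least $\mu-\lambda$ from $m_i$ to $m_{i+2}$. This bounds the number of values.

For the last assertion, choose a $p$-definable set $X\subset Q_J$ containing $q$, and a rational $\theta$, such that
$$\kappa^-<\delta(q/p)-\theta\le\delta(X)-\theta<\kappa^+ .$$
Apply (C1) and (C2) with $A=p$ and $f=q$. They give an $r>0$ such that $K(\eta)<\kappa^+$ for $\eta\ge r$, and $K(\eta)>\kappa^-$ for $\eta\ll r$. Take the largest $m$ with $\rho^{Lm}\ge r$.
\end{proof}

For an interval $\Omega=[\lambda,\mu]$ with rational endpoints, put $\ell(\Omega)=\log(|J_\lambda|/|J_\mu|)$.

\begin{lem}\label{lem:max}
There is a standard $C$ with the following property. Let $\Omega_j=[\lambda_j,\lambda_{j+1}]$ be finitely many consecutive rational intervals in $(0,\lambda^*)$, and let $\Omega_j^+\supset\Omega_j$ be rational intervals in $(0,\lambda^*)$. Then
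$$\sum_j|\Omega_j^+|\,\st\frac{\ell(\Omega_j)}{\ell(\Omega_j^+)}\le C.$$
\end{lem}
\begin{proof}
Ignore the terms that vanish. Write $W_j=J_{\lambda_j}$, $K_j=K(W_j,\cdot)$ and $\rho_j=|W_{j+1}|/|W_j|$. Apply Lemma \ref{lem:Z2} to the endpoints of $\Omega_j^+$, and transfer the result to $W_j$ using monotonicity and \eqref{eq:merge}. For consecutive values $\kappa^-<\kappa^+$, we find that $K_j$ passes from at most $\kappa^-$ to at least $\kappa^+$ when a suitable $\eta$ is multiplied by $\exp(-3L\ell(\Omega_j^+))$.

Break each such passage into multiplications by $\rho_j$, and let $V_j$ be the set of all values of $K_j$ that are met. Then
$$|V_j|\lesssim\frac{\ell(\Omega_j^+)}{|\Omega_j^+|\,\ell(\Omega_j)},$$
with an implied constant depending only on $L$, $N$ and $\delta(q)$. For $\kappa\in[0,k_0)$, let $v_j(\kappa)$ be the distance from $\kappa$ to the next larger element of $V_j$. By Cauchy--Schwarz, $\int_0^{k_0}v_j\ge k_0^2/(2|V_j|)$. So it is enough to show that $\sum_jv_j(\kappa)\le2(L+1)\delta(q)$ for every $\kappa$.

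Go through the indices $j$ of one parity in increasing order. We maintain a number $\eta$, initially large, such that $K_{j-1}(\eta)\le\kappa$. (For the first $j$, any earlier window serves as $W_{j-1}$.) By the construction of $V_j$, there is an $\eta''$ with $K_j(\eta'')\le\kappa$ such that $\eta'=\rho_j\eta''$ has $K_j(\eta')\ge\kappa+v_j(\kappa)$. Since $K_j(\eta)\le\kappa$, we have $\eta'<\eta$. Lemma \ref{lem:Z1} gives
$$v_j(\kappa)\le K_j(\eta')-K_{j-1}(\eta)\le(L+1)\big(\Lambda(W_j,\eta')-\Lambda(W_{j-1},\eta)\big).$$
By \eqref{eq:merge}, $K_{j+1}(\eta')\le K_j(\eta'')\le\kappa$, so we may continue with $\eta'$ in place of $\eta$. The increments of the monotone function $\Lambda$ add up to at most $\delta(q)$.
\end{proof}

\begin{cor}\label{cor:flat}
For almost every real $\lambda\in(0,\lambda^*)$, there is a nonstandard $T>0$ such that
$$\st\big(\ell([\mu,\mu'])/T\big)=\mu'-\mu+o_h(1)\,h$$
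for all rationals $\mu<\mu'$ within $h$ of $\lambda$. Here $o_h(1)\to0$ as the standard number $h$ tends to $0$.
\end{cor}
\begin{proof}
Fix a rational closed interval in $(0,\lambda^*)$ and call it \emph{selected}. Inside each selected interval $\Omega$, select the maximal dyadic subintervals $\Omega'$ with $\ell(\Omega')/|\Omega'|\le\ell(\Omega)/(2|\Omega|)$.

Apply Lemma \ref{lem:max} to the dyadic intervals $\Omega_j$ of a given depth, taking $\Omega_j^+$ to be the smallest selected interval that contains $\Omega_j$. The $\Omega_j$ with $\Omega_j^+=\Omega$ account for at least half of $\ell(\Omega)$. So the selected intervals have total length at most $2C$. By Borel--Cantelli, almost every $\lambda$ lies in a smallest selected interval $\Omega$.

The monotone function $\mu\mapsto\st(\ell([\min\Omega,\mu])/\ell(\Omega))$ is differentiable almost everywhere on $\Omega$. Its derivative at such a $\lambda$ is at least $1/(2|\Omega|)$. Take $T$ to be this derivative times $\ell(\Omega)$.
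\end{proof}

\subsection{Curves in close contact}

\begin{prop}\label{prop:lens}
Let $q'\equiv_pq$ have upper boundary $\gamma'$, and suppose that $g=\gamma-\gamma'\not\equiv0$. Let $\beta(\lambda)$ be the number of zeros of $g$ in $|z-x|<2|J_\lambda|$. Then for $\lambda\le\lambda^*$,
$$H(\lambda):=\Lambda(J_\lambda,\|g\|_{J_\lambda})\ge\lambda\,\beta(\lambda).$$
\end{prop}
\begin{proof}
The function $H$ is non-negative and non-decreasing, while $\beta$ is non-increasing and takes finitely many values. So it suffices to prove $H'(\lambda)\ge\beta$ at each real $\lambda$ with the following properties: $H$ has a finite derivative at $\lambda$, Corollary \ref{cor:flat} holds at $\lambda$, and $\beta(\cdot)$ equals a constant $\beta\ge1$ on a rational interval $[\lambda_-,\lambda_+]$ around $\lambda$.

Fix a positive integer $M$ and a rational $\tau\in(0,1)$. Let $h>0$ be a small rational, and let $\mu$ be a rational within $h$ of $\lambda$. Put
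$$W_i=J_{\mu+ih},\qquad \zeta_i=\|g\|_{W_i},\qquad H_i=H(\mu+ih),\qquad\rho=\exp(-hT).$$
For fixed $a$, Corollary \ref{cor:flat} gives $|J_{\mu+ah}|=\rho^{a+o_h(1)}|W_0|$. For small $h$ and $-1\le i\le M+\beta+1$, the ratios $|W_i|/|J_{\lambda_-}|$ and $|J_{\lambda_+}|/|W_i|$ are less than $\rho^{3L}$. So Lemma \ref{lem:alg}(i) gives a real $\kappa$ such that $\zeta_i\asymp|\kappa||W_i|^\beta$ and
\begin{equation}\label{eq:mono}
g(s)=\kappa(s-x)^\beta+O(\rho^{3L}\zeta_i)\qquad\text{for }|s-x|\le2|W_i| .
\end{equation}

\emph{Step 1: approximating $\kappa$.} Apply Lemma \ref{lem:Z1} to $W_{-1}\supset W_0$ and the approximant $q'$. It gives a $\zeta_2$-approximant $f$ on $W_0$ with
$$\delta(f/W_0q')\le(L+1)(H_2-H_{-1})+h\le C_1h,$$
where $C_1$ does not depend on $M$ or $h$. Let $\tilde\kappa$ be the $\beta$-th Taylor coefficient of $f-\gamma'$ at the midpoint of $W_0$. By \eqref{eq:mono} and Cauchy's estimate, $\tilde\kappa=\kappa(1+O(\rho^{2\beta-o_h(1)}))$.

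\emph{Step 2: one increment of $H$.} Let $0\le i<M$. Take a point over $W_{i+1}$, with offset $\lesssim\zeta_{i+1}$, that attains the infimum $H_{i+1}$ up to $\tau h$. Resample it in $W_i$, independently of $p,q',f$, and call the result $z=(s,t)$. By \eqref{eq:far}, $|s-x|\ge\rho^{\tau+o_h(1)}|W_i|$. By \eqref{eq:mono},
$$\frac{t-\gamma'(s)}{\tilde\kappa}=(s-x)^\beta+O\big(\rho^{\beta-o_h(1)}|W_i|^\beta\big).$$
So a real $\beta$-th root of the left side differs from $s-x$ by $O(\rho^{\beta-(\beta-1)\tau-o_h(1)}|W_i|)$. For small $h$, this is less than the length of the window
$$W_i^+=J_{\mu+(i+\beta-\beta\tau)h}.$$
By \eqref{eq:local}, $zq'fW_i$ determines $W_i^+$. Using this, and then the independence of $z$, we get
$$\delta(z/W_iq')\ge\delta(W_i^+/W_iq'f)+\delta(z/W_i^+q'f)\ge\delta(W_i^+/W_iq'f)+\delta(z/W_iq).$$
As $q'\equiv_pq$, we have $\delta(W_i^+/W_iq')=\beta(1-\tau)h$. Lemma \ref{lem:pot}, with the approximant $q'$, now gives
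$$H_{i+1}-H_i+\tau h\ge\delta(W_i^+/W_iq'f)\ge\beta(1-\tau)h-\big(\delta(f/W_iq')-\delta(f/W_{i+\beta}q')\big).$$

\emph{Step 3: summing.} The last bracket sums over $0\le i<M$ to at most $\beta\,\delta(f/W_0q')\le\beta C_1h$. Divide the sum by $Mh$ and let $h\to0$. We get $H'(\lambda)\ge\beta(1-\tau)-\tau-\beta C_1/M$. Finally let $\tau\to0$ and $M\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:plane}}
Choose a rational $\lambda<N$ so close to $N$ that
$$\sum_{j=1}^L\big(G+N-(j+1)\lambda\big)_+<\Sigma+\eps .$$
Choose distinct windows $J_\lambda=W_1\supset\dots\supset W_{L+2}=J_{\lambda^*}$. We show that $k_0=R(J_{\lambda^*},\eta_0/p)<\Sigma+\eps$, which suffices by Lemma \ref{lem:good}. We may assume $k_0>0$.

Put $p_1=p$. For $1\le l\le L+1$, obtain $p_{l+1}$ by resampling $p$ in $W_l$, independently of the earlier points. Write $p_l=(x_l,y_l)$ and $w_j=(p_1,\dots,p_j)$.

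Fix $j\le L+1$. By Lemma \ref{lem:order}, choose $q'\equiv_{w_j}q$, independent of $qp_{j+1}$ over $w_j$, whose upper boundary satisfies $|\gamma'(x_l)-y_l|\le\eta_0$ for all $l\le j$. Put $g=\gamma-\gamma'$. There are two cases.

\emph{Case 1: $\|g\|_{J_{\lambda^*}}\lesssim\eta_0$.} Then $R(J_{\lambda^*},\eta_0/w_j)=0$ by \eqref{eq:net}, and so $k_0\le\delta(w_j/p)$.

\emph{Case 2: $\|g\|_{J_{\lambda^*}}\gg\eta_0$.} Since $|g(x_l)|\le2\eta_0$, Lemma \ref{lem:alg}(ii) gives a zero of $g$ near each of $x_1,\dots,x_j$. These zeros are distinct by \eqref{eq:far}, so $j\le\beta(\lambda)\le L$. The point $p_{j+1}$ lies over $J_\lambda$, within vertical distance $O(\|g\|_{J_\lambda})$ of $\gamma'$. The pair $(p,q')$ satisfies the same assumptions as $(p,q)$, so Proposition \ref{prop:lens} applies with $q$ and $q'$ exchanged. It gives $I(p_{j+1};q')\ge j\lambda$. Hence
$$\delta(p_{j+1}/w_j)=\delta(p_{j+1}/w_jq')\le\delta(p_{j+1}/q')-\delta(J_\lambda/q')\le G+N-(j+1)\lambda .$$

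Case 1 occurs for some $j\le L+1$. Take the first such $j$ and add the inequalities from Case 2 for the smaller indices. This gives $k_0<\Sigma+\eps$. \qed

\section{Proof of the main theorem}\label{sec:main}

\subsection*{Overview of the proof}
We use induction on $k$. Fix a typical hyperedge $(p_1,\dots,p_{k-1},q)$. The link of $q$ has only planar parts, and induction finds a complete box in it whose sides consist of points close to the $p_i$. Theorem \ref{thm:plane} bounds the dimension of each side separately. If the total is small enough, then many conjugates of $q$ contain the same box. A preliminary partition of $P_k$ brings in the dimension $d$.

Let $P_1,\dots,P_{k-1}\subset\R^2$ and $P_k\subset\R^d$ be definable sets of finite dimension, in general position. Let $A$ be countable. Let $f_1,\dots,f_t$ be $A$-definable polynomials of bounded degree that have no zero on $P_1\times\dots\times P_k$. For a tuple $(p_1,\dots,p_k)$ in this product, write
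$$N_i=\delta\big(p_i/A,(p_j)_{j\ne i}\big).$$

The \emph{planar} parts are $P_1,\dots,P_{k-1}$, together with $P_k$ if $d=2$. For a planar part with $N_i>0$, fix the other vertices and let $S_i$ be the band of $(y^2-B^2)\prod f_j$ that contains $p_i$. Here $B$ is a definable number exceeding all coordinates in absolute value. This band exists because $N_i>0$ prevents the abscissa of $p_i$ from being a singular value. Proper blocks for $p_i$ are defined as in Section \ref{sec:plane}, over $A$ and the other vertices.

\begin{prop}\label{prop:box}
Let $k\ge1$. Suppose that, for some real $G$,
\begin{enumerate}
\item[(a)] $N_i>0$ and $\delta(p_i/A)\le N_i+G$ for all $i$, and $\delta(P_i\cap S_i)=N_i$ for every planar part;
\item[(b)] $N_i+N_j>G$ for $i<j<k$;
\item[(c)] $N_k$ exceeds the sum of the $d-1$ largest of the numbers $(G-lN_i)_+$, where $i<k$ and $l\ge1$.
\end{enumerate}
Let a proper block $U_i$ be given for each planar part. Then for every $u$ there are $u$-element sets $B_i\subset P_i$ containing $p_i$ such that each $f_j$ has constant sign on $B_1\times\dots\times B_k$. For the planar parts, $B_i$ can be chosen in $S_i$ over $U_i$.
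\end{prop}
\begin{proof}
For $k=1$, take conjugates of $p_1$ over $A$ and, if $d=2$, over $U_1$. Now let $k\ge2$, and write $\pp=(p_1,\dots,p_{k-1})$ and $q=p_k$. By (a) and (b), the tuple $\pp$ satisfies the hypotheses for $k-1$ parts over $Aq$, with $d=2$ and the polynomials $f_j(\cdot,q)$. It still does if we add finitely many $Aq$-definable polynomials with no zero on the product, because the new bands lie in the old ones and contain the $p_i$.

\smallskip\noindent\textbf{Parameters.}
Put $G_0=I(q;\pp/A)\le G$. Let $\theta$ be the $(d-1)$-th largest of the numbers $(G_0-lN_i)_+$, and put
$$\Sigma_0=\sum_{i<k}\sum_{l\ge1}(G_0-\theta-lN_i)_+.$$
Then $\theta\le G_0$, and (c) gives
\begin{equation}\label{eq:budget}
(d-1)\theta+\Sigma_0<N_k .
\end{equation}

If $d=2$, then $\Sigma_0=0$. In this case we choose a proper block $U\subset U_k$ with $\delta(U/A\pp)>\theta$, and we let $V$ be the vertical strip over $U$. If $d>2$, we let $V=\R^d$ and omit $U$ from all formulas.

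Now choose a small $\eps>0$ and an integer $M\ge0$ with $\theta=M\eps$. Let $D$ be a power of $2$ with $\st(\log D/\log\xi)=\eps$. Let $Z\subset\R^d$ be the zero set of $\prod f_j(\pp,\cdot)$, multiplied by $y^2-B^2$ if $d=2$.

\smallskip\noindent\textbf{Partitioning the last part.}
Put $A_0=A$. For $j=1,\dots,M$, choose an $A_{j-1}$-definable set $Q_j\subset P_k$ containing $q$, with $\delta(Q_j)<\delta(q/A_{j-1})+\eps^2$. Partition $Q_j$ by a polynomial $g_j$ of degree at most $D$, using Theorem \ref{thm:part}.

Each earlier step lowered the dimension of $q$ by at most $d\eps$, and $\delta(q/A)=N_k+G_0>d\theta$. So $\delta(q/A_{j-1})>d\eps$, and general position gives $g_j(q)\ne0$. Let $c_j$ be the cell containing $q$, and put $A_j=A_{j-1}c_j$. Then
\begin{equation}\label{eq:cell}
\delta(q/A_{j-1})-d\eps\le\delta(q/A_j)\le\delta(q/A_{j-1})-d\eps+\eps^2 .
\end{equation}

We stop if $c_j\cap V$ misses $Z$. If it meets $Z$, then $\delta(c_j/A_{j-1}\pp)\le(d-1)\eps$ by Theorem \ref{thm:part}. For $d=2$ we also have
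\begin{equation}\label{eq:free}
\delta(c_j/A_{j-1}\pp U)=0 .
\end{equation}
Indeed, $\delta(U/A_{j-1}\pp)>\theta-(j-1)\eps\ge\eps$. So $U$ contains no singular value of $Z$, and no abscissa of the $O(D)$ isolated points of $Z\cap Z(g_j)$. Each of the boundedly many arcs of $Z$ over $U$ therefore meets at most one cell.

\smallskip\noindent\textbf{Case 1: we stop at step $j$.}
Let $T$ be the connected component of $c_j\cap V$ that contains $q$. We claim that $T$ contains infinitely many points of $P_k$. For $d>2$ this holds because $\delta(q/A_j)>0$. For $d=2$, the set $V\setminus Z(g_j)$ has $O(D^2)$ components, so \eqref{eq:free} for the earlier steps gives
$$\delta(q/A_{j-1}UT)\ge\delta(q/A\pp U)-2\eps>0.$$

Choose an $Aq$-definable set $B_k\subset P_k\cap T$ with $u$ elements, containing $q$. Since $T$ is connected and misses $Z$, the signs of the defining polynomials at $(\pp,q')$ do not depend on $q'\in B_k$. For the same reason, $B_k\subset S_k$ if $d=2$. Apply the induction hypothesis to all the polynomials obtained by substituting a point of $B_k$ for the last variable. This gives $B_1,\dots,B_{k-1}$.

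\smallskip\noindent\textbf{Case 2: we complete all $M$ steps.}
By \eqref{eq:cell}, each step lowers the mutual information of $q$ and $\pp$ by at least $\eps-\eps^2$. Hence
$$I(q;\pp/A_M)\le G_0-\theta+\theta\eps .$$
This also bounds the mutual information of $q$ and $p_i$ over $A_M$ and the remaining $p_j$. The numbers $N_i$ with $i<k$ are unchanged over $A_M$, since $A_M$ is definable from $Aq$.

For each $i<k$, apply Theorem \ref{thm:plane} to $p_i$ and $q$, naming $A_M$ and the other $p_j$ as constants. We get a proper block $U_i'\subset U_i$ such that any $u$ points of $P_i\cap S_i$ over $U_i'$ have dimension at most
$$\sum_{l\ge1}(G_0-\theta+\theta\eps-lN_i)_++\eps$$
over $A_M\pp$. By induction, choose $B_1,\dots,B_{k-1}$ over the blocks $U_i'$ so that each $f_j(\cdot,q)$ has constant sign on their product. Then
$$\delta(q/A_MUB_1\dots B_{k-1})\ge\delta(q/A_M\pp U)-\Sigma_0-O(\eps),$$
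where the sets $B_i$ are regarded as tuples.

The right side is positive for small $\eps$. For $d>2$, this follows from \eqref{eq:budget}, because $\delta(q/A_M\pp)\ge N_k-(d-1)\theta$. For $d=2$, we have $\Sigma_0=0$, and \eqref{eq:free} shows that the first term is $\delta(q/A\pp U)>0$, which does not depend on $\eps$.

So $q$ has infinitely many conjugates over $A_MUB_1\dots B_{k-1}$. Each of them gives the same signs as $q$ on the box and, if $d=2$, lies in $S_k$ over $U$. Let $B_k$ consist of $u$ of them, including $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Add a small positive constant to each defining polynomial, so that $\E$ is unchanged and no polynomial vanishes on $P_1\times\dots\times P_k$. We can then move the vertices into general position without changing $\E$.

Suppose the theorem fails for some $t,k,u,d,\eps$. Take an ultraproduct of counterexamples with $\xi=n_1\cdots n_k\to\infty$. Put $\nu_i=\delta(P_i)$ and $G=\sum\nu_i-\delta(\E)$. The failure of the bound gives the strict inequalities
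$$G<\nu_i\quad(i<k),\qquad 3G<\nu_i+\nu_j\quad(i<j<k),\qquad\sigma(\vec s)\,G<\nu_k+\sum_{i<k}\frac{s_i(s_i+1)}2\nu_i,$$
the last for all $\vec s$ with $\sum s_i\le d-1$.

Choose a hyperedge with $\delta(p_1\dots p_k)=\delta(\E)$. Then $N_i\ge\nu_i-G$ for all $i$. The set of vertices that can replace $p_i$ in this hyperedge has dimension exactly $N_i$. If its dimension were larger, the other $k-1$ vertices would lie in a definable set of dimension less than $\delta(\E)-N_i$, contradicting our choice. For a planar part this set contains $P_i\cap S_i$.

So the displayed inequalities, including the case $\vec s=0$, give (a) and (b) of Proposition \ref{prop:box}. The last one rearranges to
$$\nu_k-G>\sum_{i<k}\sum_{l=1}^{s_i}\big(G-l(\nu_i-G)\big),$$
which gives (c). The proposition now produces a copy of $K_{u,\dots,u}$, a contradiction.
\end{proof}

\section{Applications}\label{sec:app}

The case $k=3$, $d=2$ lowers the exponent $12/5$ that Do \cite{Do} obtained for the following problem.

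\begin{cor}
Among $n$ points in the plane, consider the triples that span a triangle of area between $0.9$ and $1.1$. If these triples contain no $K_{u,u,u}$, then there are $O_{u,\eps}(n^{7/3+\eps})$ of them.
\end{cor}

The case $k=2$ applies to points and curves. For instance, circles are points of $\R^3$, and three distinct points lie on at most one circle.

\begin{cor}
The number of incidences between $m$ points and $n$ circles in the plane is $O_\eps\big((mn)^\eps(m^{2/3}n^{2/3}+m^{1/2}n^{5/6}+m+n)\big)$.
\end{cor}

\section{Discussion}\label{sec:disc}

Our theorem does not cover hypergraphs with two or more parts of dimension at least $3$. The induction of Section \ref{sec:main} would need a version of Theorem \ref{thm:plane} for hypersurfaces. There the windows have a shape as well as a size, and two hypersurfaces can be tangent in some directions only. We have not been able to prove such a version.

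The proof gives no explicit constants, and we do not know whether the factor $(n_1\cdots n_k)^\eps$ can be removed. Theorem \ref{thm:lower} needs $u\ge d$ in general; for smaller $u$, better bounds can hold.

\appendix
\section{Proof of Lemma \ref{lem:comb}}\label{app:comb}

We may assume $x>a$. Suppose that $\lfloor\log(x-a)\rfloor$ has dimension $h>0$ over $qa$. List the distinct integers $\lfloor\log(s-a)\rfloor$ for the abscissae $s>a$ of $P$, and cut the list into runs of length $2^m$. As for blocks, we can choose $m$ so that the run corresponding to $x$ has dimension $h/2$ over $qa$.

Let $V\ni x$ be the interval of numbers $s$ for which $\lfloor\log(s-a)\rfloor$ lies in the span of this run. Then $V$ is $p$-definable and $\delta(p/qV)>0$. A number $r$ near $V$, in the sense of Lemma \ref{lem:alg}(iii), determines $V$ together with $a$. Hence
\begin{equation}\label{eq:nonear}
\delta(r/qa)\ge h/2\qquad\text{for every $r$ near }V .
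\end{equation}
The same holds for every conjugate of $q$ over $p$. So Lemma \ref{lem:alg}(iii) applies to all differences of their boundary functions.

\smallskip\noindent\textbf{Three points.}
Recall that $p$ is not $\eps$-good. Choose proper blocks $U'\subset U\subset V$ with $n(U')<n(U)<\eps/3$. By Lemma \ref{lem:order}, $p$ has a conjugate $p^+$ over $qU$ that is independent of $p$ over $qU$ and lies to its right. This point is not over $U'$. Choose $p^-$ with $(p^-,p)\equiv_{qU}(p,p^+)$. Then $p^-$ lies to the left of $U'$, and $\delta(p^-/p)=\delta(p/p^+)=\delta(p^+/p)$.

If this common value exceeds $\eps/3$, put $w=p$ and call $p^-$ and $p^+$ the \emph{test points}. Otherwise put $w=(p^-,p,p^+)$, and take as the test point a neighbour $z$ over $U'$ with $\delta(z/p)>\eps$.

In both cases every test point has dimension greater than $n(U)$ over $w$. Also, there are three points which, read from left to right, alternate between test points and points of $w$.

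Take an infinite sequence of conjugates $q_1,q_2,\dots$ of $q$ over $w$, each with its own copy of the test points, independent over $w$. Denote their boundaries by $\gamma_n^+,\gamma_n^-$ and their widths by $\omega_n$. By \eqref{eq:test}, no test point of $q_n$ lies in $S_{q_m}$ for $m\ne n$. We use Ramsey's theorem to pass to subsequences on which finitely many properties of pairs and triples are constant.

\smallskip\noindent\textbf{The differences are monomials.}
Suppose that, for one choice of sign, every difference $\gamma_n^\pm-\gamma_m^\pm$ satisfies the second conclusion of Lemma \ref{lem:alg}(iii). We may assume that $\alpha$ and $\beta$ do not depend on $n$ and $m$. Write $c_n^\alpha,c_n^\beta$ for the corresponding coefficients of $\gamma_n^\pm$. They are given by $a$-definable functions on $Q$.

Consider $c_n=c_n^\alpha$; these numbers are distinct. Cut the ordered set of all values of this coefficient into nested runs, from the whole set down to single values. Use boundedly many levels, with each run splitting into at most $\xi^{h/5}$ runs of the next level. We may assume that all pairs $c_n,c_m$ separate at the same level. Then between any two of them lies an endpoint of a run that has dimension at most $h/5$ over $q_3a$.

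We may also assume that $(c_n)$ is monotone and that its gaps are monotone. If the gaps are non-decreasing, take such an endpoint $b$ between $c_1$ and $c_2$. Otherwise take it between $c_4$ and $c_5$. In both cases
$$A_\alpha:=|c_3-b|\asymp\min(|c_2-c_3|,|c_3-c_4|),\qquad\delta(A_\alpha/q_3a)\le h/5 .$$
Define $A_\beta$ in the same way. Up to bounded factors, $A_\alpha/A_\beta$ lies between
$$\frac{|c_2^\alpha-c_3^\alpha|}{|c_2^\beta-c_3^\beta|}\qquad\text{and}\qquad\frac{|c_3^\alpha-c_4^\alpha|}{|c_3^\beta-c_4^\beta|}.$$
So $(A_\alpha/A_\beta)^{1/(\beta-\alpha)}$ is near $V$. It has dimension at most $2h/5$ over $q_3a$, contradicting \eqref{eq:nonear}.

We may therefore assume that every difference $\gamma_n^\pm-\gamma_m^\pm$ is either zero or $(1+o(1))$ times a monomial in $s-a$ on $V$. For each choice of $\pm$, we may assume that its sign is the same for all $n<m$. Each $\omega_n$ is also $(1+o(1))$ times a monomial, since its zeros are singular values.

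\smallskip\noindent\textbf{The contradiction.}
Reversing the order of $q_1,q_2,q_3$ if necessary, we have $\gamma_1^+\le\gamma_2^+\le\gamma_3^+$ on $V$. A test point of $q_2$ lies below $\gamma_3^+$ and outside $S_{q_3}$, so it lies on or below $\gamma_3^-$. Hence $\gamma_2^-<\gamma_3^-$, and so $\gamma_1^-<\gamma_2^-$. The test point is thus above $\gamma_1^-$ and outside $S_{q_1}$, so it lies on or above $\gamma_1^+$.

It follows that $(\gamma_3^+-\gamma_1^+)/\omega_3\ge1$ at the abscissa of each test point of $q_2$. Each point of $w$ lies in $S_{q_1}$ and in the upper half of $S_{q_3}$, so at its abscissa this ratio is at most $1/2$. But the ratio is $(1+o(1))$ times a monotone function on $V$, so it cannot alternate in this way at three points. \qed

\section{Proof of Theorem \ref{thm:lower}}

We use a multipartite form of Elekes's grid construction \cite{El}. It is enough to construct parts of size $O(n_i)$, since we may then pass to random subsets or add isolated vertices. Put $Y=1/\Psi_d(\vec n)$, and write $[X]=\{1,\dots,\lceil X\rceil\}$.

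If $Y=n_i$ for some $i<k$, take all tuples through one vertex of $P_i$.

Suppose next that $Y=1/T_{\vec s}$. Put $X_i=n_i/Y\ge1$ for $i<k$. The definition of $T_{\vec s}$ then reads
$$n_k=Y\prod_{i<k}\prod_{l=1}^{s_i}\frac Y{X_i^l}.$$
Lowering a positive $s_i$ by one does not increase $T_{\vec s}$, so $Y\ge X_i^{s_i}$. Let $P_1=[X_1]\times[CY]$ for a large constant $C$, and let $P_i=[X_i]\times[Y]$ for $1<i<k$. Let $P_k$ consist of the vectors $(c_0,(c_{i,l}))$ with $c_0\in[Y]$ and $c_{i,l}\in[Y/X_i^l]$ for $1\le l\le s_i$. These vectors have at most $d$ coordinates. Define the hyperedges by
$$y_1=c_0+\sum_{1<i<k}y_i+\sum_{i<k}\sum_{l=1}^{s_i}c_{i,l}\,x_i^l .$$

All coordinates other than $y_1$ can be chosen freely, so there are at least $n_1\cdots n_k/Y$ hyperedges. In a complete box, the points of a planar side $P_i$ with $i<k$ have distinct abscissae. If each of these sides has $d$ points, then polynomial interpolation determines the vertex of $P_k$, because $s_i<d$. So the hypergraph is $K_{d,\dots,d}$-free.

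Finally, suppose that $Y=(n_in_j)^{1/3}$ for some $i<j<k$. Then $Y\le\min(n_i,n_j)$, so the construction above with two parts and $s_1=1$ applies to $P_i$ and $P_j$. It gives a $K_{2,2}$-free graph with at least $n_in_j/Y$ edges. Take its product with the remaining parts. \qed

\end{document}
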